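\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\pp}{\mathfrak p}
\newcommand{\1}{\mathbf 1}

\begin{document}

\title[Eigenvalue order statistics]{Eigenvalue order statistics for random Schr\"odinger operators with arbitrary i.i.d.\ potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest eigenvalues of $\Delta+\xi$ in large finite subsets of $\Z^d$, where $\xi$ is an i.i.d.\ field. For every $d\ge1$ and every non-degenerate law of $\xi(0)$, we prove that these eigenvalues, unfolded by the integrated density of states, converge jointly with their localization centers to a Poisson process. No regularity, tail or moment condition is needed, so Bernoulli potentials are included. We then show that the eigenvalues themselves have Gumbel order statistics, with an explicit scale, for smooth tails ranging from Weibull through doubly exponential to uniform. This contains the theorem of Biskup and K\"onig on doubly-exponential tails and extends it to almost bounded and bounded potentials.
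\end{abstract}

\maketitle

\section{Introduction and Results}

Let $(\xi(x))_{x\in\Z^d}$ be i.i.d.\ real random variables. The Anderson Hamiltonian is
\[
H:=\Delta+\xi,\qquad(\Delta f)(x):=\sum_{y\sim x}[f(y)-f(x)].
\]
Its spectrum has upper edge $\lambda_*:=\operatorname{esssup}\xi(0)\le\infty$. For finite $V\subset\Z^d$, let $H_V$ be the Dirichlet restriction of $H$ to $V$, with eigenvalues $\lambda_V=\lambda_V^{(1)}\ge\lambda_V^{(2)}\ge\cdots$, and let $N_V(a)$ count the eigenvalues larger than $a$.

Fix a non-empty bounded open set $D\subset\R^d$ whose boundary has measure zero, and put $D_L:=(LD)\cap\Z^d$. Let $\psi_1,\psi_2,\dots$ be real orthonormal eigenfunctions for $\lambda^{(1)}_{D_L},\lambda^{(2)}_{D_L},\dots$, and let $X_k$ be a maximizer of $|\psi_k|$. Biskup and K\"onig \cite{BK} assumed that $\lambda_*=\infty$ and that
\begin{equation}\label{DE}
F(r):=\log\log\frac1{\PP(\xi(0)>r)}\quad\text{is $C^1$, with}\quad F'(r)\underset{r\to\infty}\longrightarrow\frac1\rho\in(0,\infty).
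\end{equation}
They proved that the pairs $(X_k,\lambda^{(k)}_{D_L})$ have a Poisson scaling limit and that the leading eigenfunctions are localized. Our first goal is to remove every assumption on the law.

For a general law, the natural scale for the eigenvalues is given by the integrated density of states. With $\Lambda_m:=\{1,\dots,m\}^d$, its upper tail is
\[
\NN(a):=\lim_{m\to\infty}m^{-d}\,\E N_{\Lambda_m}(a).
\]
This function is non-increasing, continuous \cite{DS}, and positive exactly for $a<\lambda_*$. For real $L>1$ let $a_L$ be the largest solution of $\NN(a)=L^{-d}$, and put $g_L:=a_{L^{3/4}}-a_{L^{2/3}}>0$. We write $|\cdot|$ for the supremum norm on $\Z^d$.

\begin{theorem}[Poisson convergence and localization for all laws]\label{T1}
Let $d\ge1$ and suppose that $\xi(0)$ is not a.s.\ constant. As $L\to\infty$:
\begin{enumerate}
\item The point process
\[
\Bigl\{\bigl(X_k/L,\ L^d\NN(\lambda^{(k)}_{D_L})\bigr)\colon k=1,\dots,|D_L|\Bigr\}
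\]
converges in law to the Poisson process on $\R^d\times[0,\infty)$ with intensity $\1_D\,dx\otimes ds$.
\item For each $\omega>0$ there is $c>0$ such that, for each fixed $k$ and with probability tending to one, $\lambda^{(k)}_{D_L}$ is simple, $|\psi_k(z)|\le e^{-L^c}$ whenever $|z-X_k|>L^\omega$, and
\begin{equation}\label{var}
\min_{y\in\R^d}\sum_z\|z-y\|_2^2\,\psi_k(z)^2\le\frac d{g_L}+\frac1L .
\end{equation}
\end{enumerate}
\end{theorem}

In particular, for every non-degenerate law,
\begin{equation}\label{unif}
\sup_{a\in\R}\Bigl|\PP(\lambda_{D_L}\le a)-e^{-|D_L|\NN(a)}\Bigr|\underset{L\to\infty}\longrightarrow0 .
\end{equation}
Unfolding cannot be replaced by an affine map in this generality. Indeed, $\lambda_{D_L}$ is within $2d$ of $\max_{D_L}\xi$, and for slowly varying tails the latter has no non-degenerate affine limit.

By \eqref{unif}, an affine limit exists exactly when $\NN$ is in a max-domain of attraction. Our second goal is to verify this for smooth tails. Write $\xi(0)\overset{\rm law}=U(E)$, where $U$ is non-decreasing and $E$ is exponential with mean one.

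\begin{assumption}\label{ass}
Near infinity, $U$ is $C^1$ with $U'>0$. With $\kappa(t):=tU'(t)$, one of the following holds as $t\to\infty$:
\begin{enumerate}
\item[(A)] $\kappa$ is regularly varying with index $\gamma\ge0$;
\item[(B)] $\kappa$ is regularly varying with index $-1/\beta<0$;
\item[(C)] $U'(t)\sim ce^{-t/\alpha}$ for some $c,\alpha>0$. In this case we put $\beta:=0$.
\end{enumerate}
In cases {\rm(B)} and {\rm(C)} the potential is bounded above, and we normalize $\lambda_*=0$.
\end{assumption}

Condition \eqref{DE} is the special case $\kappa(t)\to\rho$ of (A). Case (A) also contains Weibull and Gaussian tails, the tails $\exp(-e^{r^p})$ for all $p>0$, and $\exp(-e^{1/|r|})$ as $r\uparrow0$. Case (B) contains $\exp(-|r|^{-\beta})$ as $r\uparrow0$. Case (C) says that $\xi(0)$ has, near its upper edge, a continuous density asymptotic to a multiple of $|r|^{\alpha-1}$. The uniform law has $\alpha=1$. Define
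\[
h(a):=\kappa(U^{-1}(a))\ \text{ in case (A)},\qquad h(a):=\frac{|a|}{\beta+d/2}\ \text{ in cases (B) and (C)}.
\]

\begin{theorem}[Gumbel order statistics]\label{T2}
Let $d\ge1$, suppose Assumption~\ref{ass}, and set $b_L:=h(a_L)/(d\log L)$. Then
\[
\Bigl\{\bigl(X_k/L,\ (\lambda^{(k)}_{D_L}-a_L)/b_L\bigr)\colon k=1,\dots,|D_L|\Bigr\}
\]
converges in law to the Poisson process with intensity $\1_D\,dx\otimes e^{-s}ds$. Moreover, $g_L\asymp h(a_L)$.
\end{theorem}

Under \eqref{DE} we have $b_L\sim\rho/(d\log L)$, and Lemma~\ref{L:LD}(1) below gives $a_L\sim\rho\log\log L$. Since $g_L\asymp1$, the bound \eqref{var} confines $\psi_k$ to a tight neighborhood of $X_k$. We thus recover both parts of the main theorem of \cite{BK}. For the uniform law on $[-1,0]$ we obtain Gumbel statistics in every dimension, with
\[
|a_L|\asymp\Bigl(\frac{\log\log L}{\log L}\Bigr)^{2/d},\qquad b_L=\frac{2|a_L|}{d^2\log L}.
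\]
Theorem~\ref{T2} is not a complete classification. In particular, for Bernoulli potentials in $d\ge2$ we prove Theorem~\ref{T1}, but we do not decide whether an affine limit exists.

\section{Road map to proofs}

The proof of Theorem~\ref{T1} never identifies the shape of the potential that produces a large eigenvalue. It relies on positivity of ground states and on monotonicity in $\xi$.

\subsection*{STEP 1: One eigenvalue per box}
A large second eigenvalue forces two disjoint sets to have large principal eigenvalues. This gives a substitute for the Minami estimate that holds for every law.

\begin{proposition}\label{P:BK}
For every finite connected $V$ and every $a$,
\[
\PP(\lambda_V^{(2)}>a)\le\PP(\lambda_V>a)^2.
\]
\end{proposition}

\subsection*{STEP 2: Decay away from rare sites}
If a principal eigenvalue lies just below $a$, raising one value of the potential pushes it above $a$. This gives a Wegner-type bound in terms of $\NN(a)$. A short multiscale argument then shows that eigenfunctions near the top decay away from a set of sites whose density is only slightly above $L^{-d}$.

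\subsection*{STEP 3: Coupling to i.i.d.\ variables}
Cutting $D_L$ into boxes now causes only a tiny error. Sperner's theorem shows that a box eigenvalue is unlikely to be that close to a given level. Let $Q_i$ be the translates of $\Lambda_\ell$ by $(\ell+1)\Z^d$, and let $\phi_i$ be their positive normalized ground states.

\begin{theorem}[Coupling]\label{T:coupling}
Let $\xi(0)$ be non-constant and fix $T<\infty$ and $\omega\in(0,\frac1{10}]$. There are $c=c(d,\omega)>0$ and integers $\ell=\ell_L\to\infty$ with $\ell\le L^\omega$ such that the following holds, uniformly in $a<\lambda_*$ with $\NN(a)\le TL^{-d}$.
\begin{enumerate}
\item $\PP(\lambda_{\Lambda_\ell}>a)=\ell^d\NN(a)+o(\ell^dL^{-d})$.
\item With probability tending to one, the spectral projection of $H_{D_L}$ on $(a,\infty)$ is within $e^{-L^c}$, in norm, of the orthogonal projection on the span of $\{\phi_i\colon Q_i\subset D_L,\ \lambda_{Q_i}>a\}$.
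\end{enumerate}
\end{theorem}

\subsection*{STEP 4: The max-order class}
Theorem~\ref{T2} is then reduced to a sharp form of the Lifshitz tail.

\begin{theorem}\label{T:tail}
Suppose Assumption~\ref{ass} and let $b(a):=h(a)/\log(1/\NN(a))$. Then, locally uniformly in $s\in\R$,
\[
\frac{\NN(a+sb(a))}{\NN(a)}\longrightarrow e^{-s}\qquad\text{as }a\uparrow\lambda_*.
\]
\end{theorem}

To prove this, we stretch the large values of the field and follow the response of the eigenvalue. A long stretch, compared with a scaling law for $\log\NN$, determines the typical rate of response. A short stretch then gives the claim.

\section{Connections}

For tails heavier than doubly exponential, Poisson limits go back to Grenkova, Molchanov and Sudarev \cite{GMS} and to work of Astrauskas and Molchanov, surveyed in \cite{As}. That end of case (A) is not new, up to the precise regularity conditions. The doubly-exponential case is due to Biskup and K\"onig \cite{BK}, who expected an extension to lighter tails. The almost bounded and bounded classes were analyzed on the large-deviation scale in \cite{BK01,HKM}.

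Minami \cite{Mi} proved Poisson statistics inside the localized spectrum for laws with a bounded density. For such laws, Germinet and Klopp \cite{GK} reached the spectral edge in $d=1$. Their condition on $\NN$ fails at the edge for the Laplacian with bounded potentials in $d\ge2$. The survey \cite[Section~1.2]{As} records Poisson convergence for tails lighter than doubly exponential as open, both for $d\ge2$ and under general regularity conditions.

For singular laws, Han \cite{Han} recently proved unfolded Poisson statistics in $d=1$ at interior energies, for every bounded non-constant potential. Edge localization for Bernoulli potentials in higher dimensions is treated by Li, Liu and Zhang \cite{LLZ}. For Poissonian obstacles, Sznitman \cite{Sz} bounded the spectral gap from below on its conjectured scale. We use none of these results.

Several of our tools are borrowed. Proposition~\ref{P:BK} combines the nodal-domain bound used in \cite{BK} with the van den Berg--Kesten inequality \cite{vdBK}. In $d=1$, Bourgain \cite{Bo} reduced two close eigenvalues to events on disjoint intervals. The multiscale argument is a simple case of that in \cite{FS,vDK}. Sperner's theorem was brought to this subject by Bourgain and Kenig \cite{BoK}, and Bernoulli decompositions of general laws were developed in \cite{AGKW}. Moving the large values of the field to find the max-order class is the idea of \cite{BK}. Spatial dilations of the disorder appear in \cite{Sz}.

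\section{Spectral gap and local eigenvalue estimates}

Functions on $V$ are extended by zero, and $\EE(f):=-\langle f,\Delta f\rangle$. The eigenvalue equation reads
\begin{equation}\label{eig}
(\lambda+2d-\xi(x))\psi(x)=\sum_{y\sim x}\psi(y),\qquad x\in V.
\end{equation}
By interlacing, deleting $j$ sites from $V$ lowers $N_V(a)$ by an amount between $0$ and $j$. Deleting the hyperplanes between translates of $\Lambda_m$ therefore gives
\begin{equation}\label{IDS}
\frac{\PP(\lambda_{\Lambda_m}>a)}{(m+1)^d}\le\frac{\E N_{\Lambda_m}(a)}{(m+1)^d}\le\NN(a)\le\frac{\E N_{\Lambda_m}(a)}{(m+1)^d}+\frac dm .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:BK}]
A second eigenfunction $\psi$ takes both signs. By \eqref{eig}, $\langle\psi_\pm,(H-\lambda^{(2)}_V)\psi_\pm\rangle\ge0$. Hence $\lambda_V^{(2)}>a$ implies that there are disjoint $S,S'\subset V$ with $\lambda_S>a$ and $\lambda_{S'}>a$. We recall why this event has probability at most $\PP(\lambda_V>a)^2$.

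Enumerate $V$ as $x_1,x_2,\dots$ and let $\xi'$ be an independent copy of $\xi$. Let $\xi^j$ equal $\xi'$ on $x_1,\dots,x_j$ and $\xi$ elsewhere. Let $A_j$ be the event that there are $S,S'\subset V$ with $S\cap S'\subset\{x_1,\dots,x_j\}$, $\lambda_S(\xi)>a$ and $\lambda_{S'}(\xi^j)>a$.

Fix all variables except those at $x_j$. Then $A_{j-1}=\{\xi(x_j)\in J\cup J'\}$, where $J$ corresponds to pairs with $x_j\notin S'$ and $J'$ to pairs with $x_j\notin S$. Both are increasing subsets of $\R$, so one contains the other. Since $A_j$ contains $\{\xi(x_j)\in J\}$ and $\{\xi'(x_j)\in J'\}$, we get $\PP(A_{j-1})\le\PP(A_j)$. Finally, $\PP(A_{|V|})=\PP(\lambda_V>a)^2$.
\end{proof}

Fix $u<u'$ such that $p:=\min\{\PP(\xi(0)\le u),\PP(\xi(0)\ge u')\}>0$, and put $\delta:=u'-u$. Call $x$ \emph{low} if $\xi(x)\le u$. Set
\[
\Gamma=\Gamma(a):=|a|+|u|+2d+2/\delta .
\]

\begin{lemma}\label{L:Weg}
For $a\ge(u+u')/2$ and integers $m,s\ge1$,
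\[
\PP\bigl(\lambda_{\Lambda_m}>a-m^{-d}\Gamma^{-3s}\bigr)\le Cm^{2d}\NN(a)+m^d(1-p)^s\1_{\{s<m\}} .
\]
\end{lemma}

\begin{proof}
Suppose that $\lambda:=\lambda_{\Lambda_m}\in(a-m^{-d}\Gamma^{-3s},a]$. Let $\psi$ be the positive normalized ground state and $x$ a maximizer of $\psi$. By \eqref{eig}, $\xi(x)\ge\lambda>u$. Let $y=x+je_1$, $j\ge1$, be the first site on this ray that is low or outside $\Lambda_m$. Off an event whose probability is bounded by the last term in the claim, $j\le s$. Applying \eqref{eig} along the ray gives
\[
\sigma:=\sum_{z\sim y}\psi(z)\ge m^{-d/2}\Gamma^{1-s}.
\]
Put $\zeta:=\lambda+2d-u\in[2d,\Gamma]$ and $\psi_0:=\psi\1_{\{y\}^c}$. Then
\[
\langle\psi_0,(H-\lambda)\psi_0\rangle=-\sigma\psi(y)\ge-\sigma^2/\zeta .
\]
Now reset $\xi(y)$ to $u'$. The function $f:=\psi_0+(\sigma/\zeta)\1_{\{y\}}$ satisfies $\|f\|^2\le2$ and $\langle f,(H-\lambda)f\rangle\ge\delta\sigma^2/\zeta^2\ge2m^{-d}\Gamma^{-3s}$. So after the reset, $\lambda_{\Lambda_{m+1}}>a$.

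For fixed $y$, this last event is independent of $\xi(y)$. By monotonicity its probability is at most $p^{-1}\PP(\lambda_{\Lambda_{m+1}}>a)$. Sum over $y$, add the event $\lambda>a$, and use \eqref{IDS}.
\end{proof}

\section{Eigenfunction decay}

In this section and the next, $T$ and $\omega$ are fixed, $L$ is large, and $a<\lambda_*$ satisfies $\NN(a)\le TL^{-d}$. Thus $a\to\lambda_*$ as $L\to\infty$. All estimates are uniform in $a$. We write $B_j(x):=\{y\colon|y-x|\le j\}$.

\subsection{Regular sites}
Put $\pp:=\lceil70d^2/\omega\rceil$. Consider the scales $j=2^{16i}j_0$, $i\ge0$, where $j_0$ is a large constant chosen below. Let $n$ be the largest scale with $n^{\pp+3d}\le L^d$, and set $a':=a-\Gamma^{-n}$.

If $\lambda_V<a'$, the matrix $G_V:=(a'-H_V)^{-1}$ has non-negative entries, which increase with $V$. Call $v\ge0$ a \emph{subsolution} on $V$ if $(H-a')v\ge0$ there. Such a function obeys
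\begin{equation}\label{Poisson}
v(x)\le\sum_{y\in V}\ \sum_{z\notin V,\ z\sim y}G_V(x,y)v(z),\qquad x\in V.
\end{equation}
By \eqref{eig}, if $\psi$ is a Dirichlet eigenfunction of any finite set with eigenvalue at least $a'$, then $|\psi|$ is a subsolution on all of $\Z^d$.

Say that $x$ is \emph{$j$-regular} if
\[
\lambda_{B_j(x)}\le a'-\Gamma^{-4\sqrt j}\quad\text{and}\quad G_{B_j(x)}(x,y)\le\Gamma^{-j^{3/4}}\ \text{ whenever }|y-x|=j .
\]
For $j\ge j_0$, \eqref{Poisson} then gives, for every subsolution on $B_j(x)$,
\begin{equation}\label{contract}
v(x)\le\Gamma^{-j^{3/4}/2}\max_{B_{j+1}(x)}v .
\end{equation}
\emph{Regular} will mean $n$-regular. This property of $x$ depends only on $\xi$ in $B_n(x)$.

\begin{lemma}\label{L:MSA}
If $j_0$ is large enough, then $\PP(x\text{ is not regular})\le n^{4d}L^{-d}$ for large $L$.
\end{lemma}

\begin{proof}
Let $p_j$ be the probability that $0$ is not $j$-regular. We show that $p_j\le j^{-\pp}$ for all scales $j\le n$. This suffices, because $n^{-\pp}\le Cn^{3d}L^{-d}$.

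\emph{The initial scale $j=j_0$.} Suppose first that $\lambda_*=\infty$. With probability tending to one as $L\to\infty$, we have $\xi\le a/2$ on $B_j(0)$. The Neumann series then gives $G_{B_j(0)}(0,y)\le(6d/a)^{j}$ for $|y|=j$, and $0$ is $j$-regular.

If $\lambda_*<\infty$, then $\Gamma$ is bounded. Put $s:=\lceil\log^2j\rceil$. With probability at least $1-j^{-\pp}$, every $s$ consecutive sites of $B_j(0)$ in direction $e_1$ include a low site. On this event, every $f$ supported in $B_j(0)$ satisfies
\[
\|f\|^2\le Cs\sum_{x\text{ low}}f(x)^2+Cs^2\EE(f).
\]
Hence $\lambda_{B_j(0)}\le\lambda_*-2g\le a'-g$ for large $L$, where $g:=cs^{-2}$. The Combes--Thomas estimate \cite[Chapter~11]{Ki} gives $G_{B_j(0)}(0,y)\le2g^{-1}e^{-g|y|/(12d)}$. So $0$ is $j$-regular if $j_0$ is large.

\emph{The step from $j$ to $j'=2^{16}j\le n$.} Suppose that $\lambda_{B_{j'}(0)}\le a'-\Gamma^{-4\sqrt{j'}}$, so that all entries of $G:=G_{B_{j'}(0)}$ are at most $\Gamma^{4\sqrt{j'}}$. Suppose also that any two sites of $B_{j'}(0)$ that are not $j$-regular are within distance $2j$.

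Let $|y|=j'$. One of the points $0,y$, say $z$, has no such site at distance less than $j'/2-j$. Call the other point $z'$. The function $G(\cdot,z')$ is a subsolution off $z'$, so we can iterate \eqref{contract} $2^{14}$ times, starting from $z$. This gives
\[
G(0,y)\le\Gamma^{4\sqrt{j'}-2^{13}j^{3/4}}\le\Gamma^{-(j')^{3/4}},
\]
so $0$ is $j'$-regular. Independence and Lemma~\ref{L:Weg}, with $s=\lceil\sqrt{j'}\,\rceil$, now yield
\[
p_{j'}\le(2j'+1)^{2d}p_j^2+C(j')^{2d}L^{-d}+e^{-(j')^{1/3}}.
\]
Since $\pp>2d$ and $L^{-d}\le(j')^{-\pp-3d}$, this is at most $(j')^{-\pp}$ if $j_0$ is large.
\end{proof}

\subsection{Barriers}
Introduce the scales
\[
M:=n^{10d},\qquad w:=M^6,\qquad\ell:=M^7\le L^\omega .
\]
They do not depend on $a$, and each is of the order of a positive power of $L$.

Because the lower tail of $\xi(0)$ is arbitrary, we must keep track of very negative values. If $d\ge2$, put $t:=\Gamma^{M^2}$. If $d=1$, let $t$ be the least number with $t\ge\Gamma^{M^2}$ and $\PP(\xi(0)<-t)\le M^{-2}$. Call $x$ a \emph{barrier} if $\xi(x)<-t$, and set
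\[
\varepsilon:=t^{-3M}\le a-a'.
\]
If $t>\Gamma^{M^2}$, then $d=1$ and $\PP(\xi(0)\le-t)\ge M^{-2}$. In that case let $\Omega$ be the event that every $M^3$ consecutive sites of $[-L^4,L^4]$ include one with $\xi\le-t$. Otherwise let $\Omega$ be the sure event. In both cases $\PP(\Omega^c)\le3L^4e^{-M}$.

\begin{lemma}\label{L:decay}
Let $|x|\le L^{d+2}$. Let $v\le1$ be a subsolution on $\Z^d$ that vanishes at all non-regular sites of $B_w(x)$. Then $v(x)\le t^{-M^2}$ on $\Omega$.
\end{lemma}

\begin{proof}
If $t=\Gamma^{M^2}$, iterate \eqref{contract} $M^4$ times with $j=n$.

Otherwise $d=1$. For $|y-x|\le w-2M^3$, pick $z<y<z'$ within distance $M^3$ of $y$ with $\xi(z),\xi(z')\le-t$. Let $y_0$ maximize $v$ on $(z,z')$. If $v(y_0)>0$, then $y_0$ is regular. Applying \eqref{Poisson} in $B_n(y_0)\cap(z,z')$ gives
\[
v(y_0)\le2\Gamma^{-n^{3/4}}v(y_0)+\Gamma^{4\sqrt n}\,(v(z)+v(z')).
\]
Also $v(z)\le2t^{-1}(v(z-1)+v(z+1))$, and likewise at $z'$. Hence $v(y)\le t^{-1/2}\max_{B_{M^3+1}(y)}v$. Iterate this $2M^2$ times.
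\end{proof}

\section{Coupling to i.i.d.\ random variables}

\subsection{Anti-concentration}
Write $Q:=\Lambda_\ell$.

\begin{lemma}\label{L:window}
$\PP(|\lambda_Q-a|\le\varepsilon)=o(\ell^dL^{-d})$.
\end{lemma}

\begin{proof}
Suppose that $|\lambda_Q-a|\le\varepsilon$. Let $\psi$ be the positive normalized ground state and $x$ its first maximizer in lexicographic order. By \eqref{contract}, $x$ is not regular. By \eqref{eig}, it is not a barrier.

By Lemma~\ref{L:MSA}, the case $\operatorname{dist}(x,Q^c)\le M$ has probability at most $CM\ell^{d-1}n^{4d}L^{-d}=o(\ell^dL^{-d})$, and we discard it. Let $\KK$ be the connected component of $x$ in the set of non-barrier sites.

\emph{The case $|\KK|\ge M$.} Choose $u_0$ with $\PP(u_0\le\xi(0)\le u)\ge p/2$. We can generate the field as follows. Each site is independently \emph{free} with probability $p$. At a free site we sample one value from the law conditioned on $[u_0,u]$ and one from the law conditioned on $[u',\infty)$, and a fair coin selects one of them. At the other sites we sample from the residual law. For large $L$, free sites are never barriers.

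Fix $x$. Choose a connected set $Y\subset\KK$ with $x\in Y$ and $|Y|=M$, by a rule depending only on $x$ and the set of barriers. At least $M/2$ sites of $Y$ lie outside $B_n(x)$. Given the set of barriers and the field in $B_n(x)$, these sites are independently free with probability at least $p$. Condition on everything except the coins at the free sites of $Y\setminus B_n(x)$. This fixes $Y$ and the regularity of $x$.

On the event under consideration, \eqref{eig} gives $\psi(y)^2\ge\ell^{-d}(2t)^{-2M}$ for $y\in Y$. Switching one or more coins to their upper values thus raises $\lambda_Q$ by at least $\delta\ell^{-d}(2t)^{-2M}>2\varepsilon$. So the coin outcomes that realize the event, with maximizer $x$, form an antichain. By Sperner's theorem, an antichain in $\{0,1\}^j$ has uniform measure at most $j^{-1/2}$. Averaging over the number of free sites and summing over $x$, we bound the probability of this case by
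\[
\ell^d\cdot n^{4d}L^{-d}\cdot CM^{-1/2}=o(\ell^dL^{-d}).
\]

\emph{The case $|\KK|<M$.} At a barrier $y$, \eqref{eig} gives $\psi(y)\le4d\psi(x)/t$. Using $\psi\1_\KK$ as a test function, we get $\lambda_\KK\ge\lambda_Q-CM/t$. Consequently
\begin{equation}\label{encl}
\lambda_\KK>a-m^{-d}\Gamma^{-3m}\qquad\text{for all }m\le2dM .
\end{equation}
Put $\pi:=\PP(\xi(0)<-t)$, which tends to zero.

If $d=1$, then $\KK$ is an interval of length $m<M$ between two barriers. By independence and Lemma~\ref{L:Weg} with $s=m$, the probability is at most
\[
C\ell\pi^2\sum_{m<M}m^2L^{-1}\le C\ell L^{-1}/M .
\]
If $d\ge2$, let $\mathfrak c$ be the set of neighbors of $\KK$ that lie in an infinite component of $\KK^c$. It consists of $m\le2dM$ barriers, and it is connected when sites at supremum distance one count as adjacent \cite{Ti}. There are at most $\ell^dC^m$ such sets of size $m$ in $Q$. The smallest box containing $\mathfrak c$ has sides at most $m$ and contains $\KK$. The principal eigenvalue of this box with $\mathfrak c$ removed is independent of $\xi|_{\mathfrak c}$ and is at least $\lambda_\KK$. By \eqref{encl} and Lemma~\ref{L:Weg}, the probability is at most
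\[
C\ell^dL^{-d}\sum_{m\ge1}(C\pi)^mm^{2d}=o(\ell^dL^{-d}).\qedhere
\]
\end{proof}

Combining this lemma with \eqref{IDS} and Proposition~\ref{P:BK}, we obtain
\begin{equation}\label{second}
\PP(\lambda_Q>a-\varepsilon)\le C\ell^dL^{-d},\qquad\PP(\lambda_Q^{(2)}>a-\varepsilon)\le C\ell^{2d}L^{-2d}.
\end{equation}
Since $N_Q\le\ell^d\le L^{d/10}$, it follows that
\begin{equation}\label{mean}
\E N_Q(a-\varepsilon)=\PP(\lambda_Q>a)+o(\ell^dL^{-d}).
\end{equation}

\subsection{Approximation by independent boxes}

\begin{proof}[Proof of Theorem~\ref{T:coupling}]
Let $\Sigma:=\Z^d\setminus\bigcup_iQ_i$. For $V\subset B_{L^{d+2}}(0)$, let $Z_V$ be the set of non-regular sites of $V$ within distance $w+1$ of $\Sigma$. We claim that, on $\Omega$,
\begin{equation}\label{sandwich}
\sum_{Q_i\subset V}N_{Q_i}(a)\le N_V(a)\le|Z_V|+\sum_{Q_i\cap V\ne\emptyset}N_{Q_i}(a-\varepsilon).
\end{equation}
The left inequality is interlacing. For the right one, put $V':=V\setminus Z_V$. Let $f$ be a unit vector in the spectral subspace of $H_{V'}$ for $(a,\infty)$. Lemma~\ref{L:decay}, applied to each eigenfunction, gives $|f|\le|V|t^{-M^2}$ on $\Sigma$. The sites of $\Sigma\cap V'$ are regular, so $\xi\le a+2d$ there. With $f_0:=f\1_{\Sigma^c}$ we therefore have
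\[
0<\langle f,(H-a)f\rangle\le\langle f_0,(H-a)f_0\rangle+C\|f\1_\Sigma\|\le\langle f_0,(H-a+\varepsilon)f_0\rangle .
\]
By the minimax principle, $N_{V'}(a)\le N_{V'\setminus\Sigma}(a-\varepsilon)$. Interlacing now gives \eqref{sandwich}.

If $V$ is $D_L$ or a cube of side at least $\ell$, Lemma~\ref{L:MSA} yields
\[
\E|Z_V|\le C|V|(w/\ell)n^{4d}L^{-d}=o(|V|L^{-d}).
\]
Take $V=\Lambda_m$ with $m+1=(\ell+1)\lfloor L\rfloor^{d+1}$. Then \eqref{IDS}, \eqref{sandwich} and \eqref{mean} give
\[
\NN(a)\le(\ell+1)^{-d}\,\PP(\lambda_Q>a)+o(L^{-d}).
\]
The reverse bound is in \eqref{IDS}. This proves (1).

Now take $V=D_L$. It meets $O(L^d\ell^{-d})$ cubes $Q_i$, and all but $o(L^d\ell^{-d})$ of these lie inside it. By Lemma~\ref{L:window} and \eqref{second}, the following hold with probability tending to one:
\begin{itemize}
\item $\Omega$ occurs and $Z_V=\emptyset$;
\item each cube that meets $V$ and has $\lambda_{Q_i}>a-\varepsilon$ lies inside $V$, and satisfies $\lambda_{Q_i}>a+\varepsilon$ and $\lambda^{(2)}_{Q_i}\le a-\varepsilon$.
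\end{itemize}
By \eqref{sandwich}, the two projections in (2) then have equal rank. For each of these cubes, Lemma~\ref{L:decay} gives $\|(H_V-\lambda_{Q_i})\phi_i\|\le C\ell^dt^{-M^2}$. So the component of $\phi_i$ in the spectral subspace for $(-\infty,a]$ has norm at most $C\ell^dt^{-M^2}/\varepsilon\le e^{-M}$. Since the ranks agree, the projections differ by at most $|V|e^{-M}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
We may assume $\omega\le\frac1{10}$. Fix $T$. For $0<s\le T$ put $a(s):=a_{Ls^{-1/d}}$, so that $\lambda>a(s)$ is equivalent to $L^d\NN(\lambda)<s$. The variables $\lambda_{Q_i}$ are i.i.d. Let $z_i$ be the center of $Q_i$. By Theorem~\ref{T:coupling}(1), the points
\[
\bigl(z_i/L,\ L^d\NN(\lambda_{Q_i})\bigr),\qquad Q_i\subset D_L,
\]
converge on $\R^d\times[0,T)$ to the stated Poisson process.

Split $[0,T)$ into $j$ equal intervals and apply Theorem~\ref{T:coupling}(2) at their right endpoints. With probability at least $1-C/j-o(1)$, each interval contains at most one of the numbers $L^d\NN(\lambda_{Q_i})$. On this event, subtract the projections at consecutive endpoints. We find that an interval containing $L^d\NN(\lambda_{Q_i})$ contains exactly one unfolded eigenvalue $L^d\NN(\lambda^{(k)}_{D_L})$, and the other intervals contain none. Moreover, for one choice of sign,
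\begin{equation}\label{close}
\|\psi_k\mp\phi_i\|\le4e^{-L^c}.
\end{equation}
In particular $X_k\in Q_i$. Letting $L$, $j$ and $T$ tend to infinity in this order proves (1). After decreasing $c$, it also proves the first two assertions of (2).

By Proposition~\ref{P:BK} and \eqref{IDS}, the expected number of cubes $Q_i\subset D_L$ with $\lambda^{(2)}_{Q_i}>a_{L^{2/3}}$ is at most $C\ell^dL^{-d/3}=o(1)$. Since $a(T)\ge a_{L^{3/4}}$ for large $L$, the cubes appearing in \eqref{close} have spectral gap at least $g_L$, with probability tending to one. Let $f$ be a coordinate function, centered so that $\sum f\phi_i^2=0$. Then
\[
g_L\|f\phi_i\|^2\le\langle f\phi_i,(\lambda_{Q_i}-H)f\phi_i\rangle=\sum_{\{x,y\}\colon x\sim y}\phi_i(x)\phi_i(y)(f(x)-f(y))^2\le1 .
\]
Summing over the coordinates and using \eqref{close} gives \eqref{var}.
\end{proof}

\section{Determining the max-order class}

We now suppose Assumption~\ref{ass} and write $\xi(x)=U(E_x)$ with i.i.d.\ exponentials $E_x$. We use the uniform convergence theorem and Potter's bounds for regularly varying functions \cite{BGT}, together with two standard inequalities.

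The first is Gagliardo--Nirenberg combined with H\"older: if $W\ge0$ and $\|\psi\|=1$, then
\begin{equation}\label{GN}
\sum_xW(x)\psi(x)^2\le C\|W\|_{2d}\,\EE(\psi)^{1/4}.
\end{equation}
The second is IMS localization. For $j\le j'/2$, there are functions $\chi_i$ with $\sum\chi_i^2=1$, supported in the translates of $\Lambda_{j'}$ by $(j'-j)\Z^d$, such that
\begin{equation}\label{IMS}
\langle f,Hf\rangle\le\sum_i\langle\chi_if,H\chi_if\rangle+Cj^{-2}\|f\|^2 .
\end{equation}

\subsection{Scales}
All asymptotics below refer to a reference level $a_0\uparrow\lambda_*$. Put $q:=U^{-1}(a_0)$ and $h:=h(a_0)$. In case (A) let
\[
\nu:=\max\{1,h^{-1/2}\}=q^{o(1)},\qquad I_0:=q\nu^d,\qquad m:=1,\qquad K:=q^{1/2}.
\]
In cases (B) and (C) let $\eta:=-\xi$, $\Phi(y):=-\log\PP(\eta(0)\le y)$ and $R:=|a_0|^{-1/2}$, and let
\[
I_0:=qR^d,\qquad m:=\lfloor R^{1/(4d+8)}\rfloor,\qquad\eta_1:=R^{-3/2},\qquad K:=\Phi(\eta_1).
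\]
In case (B), $\Phi$ is regularly varying at zero with index $-\beta$. In case (C), $\Phi(y)=\alpha\log(1/y)+O(1)$. Put $\vartheta:=1$ in cases (A) and (B), and $\vartheta:=1/\log R$ in case (C).

Let $B:=\Lambda_r$, where $r\sim I_0^4$ is a multiple of $m$, and define
\[
\GG(a)=e^{-I(a)}:=\PP(\lambda_B>a),\qquad b:=\frac h{I(a_0)},\qquad\Theta:=\vartheta I(a_0).
\]
Use \eqref{IMS} with $j'=r$ and $j\approx\sqrt r$, the minimax principle, and the bound $\E N_B\le\GG+r^d\GG^2$ from Proposition~\ref{P:BK}. Together with \eqref{IDS} these give
\begin{equation}\label{transfer}
(r+1)^{-d}\GG(a)\le\NN(a)\le(1+o(1))\,r^{-d}\GG(a-C/r),
\end{equation}
provided $r^d\GG(a-C/r)\to0$.

Tile $\Z^d$ by the translates of $\Lambda_m$, which we call \emph{cells}, and put $k:=m^d$. Let $S$ be the union of the cells in $B$ on which $E_x>K$ at every site. Define
\[
\Xi:=\sum_{x\in S}E_x,\qquad\varrho:=\sum_{x\in S}(E_x-K).
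\]
Each cell contributes a factor at most $1+(\theta^{-1}e^{-\theta K})^k$ to $\E e^{(1-\theta)\Xi}$. Hence
\begin{equation}\label{Chernoff}
\PP(\Xi\ge y)\le2e^{-(1-\theta)y}
\end{equation}
for $\theta=1/2$ in all cases, and also for $\theta=q^{-1/4}$ in case (A).

\begin{lemma}\label{L:LD}
There is $c_0>0$ such that:
\begin{enumerate}
\item Uniformly for $|a-a_0|\le c_0h$, we have $I(a)\asymp I_0$, and $\lambda_B>a$ implies $\varrho\ge cI_0$.
\item For each $|\tau|\le c_0$,
\[
I(a_0+\tau\Theta b)=I(a_0)+\Theta\bigl(\tau+O(\tau^2)+o(1)\bigr).
\]
\end{enumerate}
\end{lemma}

Note that $\Theta b=\vartheta h$. Part (1) also gives $\Theta\to\infty$, $1/r=o(b)$ and $r^d\GG(a)\to0$. We first deduce the theorems from this lemma.

\subsection{Stretching the field}

\begin{proof}[Proof of Theorem~\ref{T:tail}]
Let $a=a_0+O(b)$. By Lemma~\ref{L:LD}(2) and monotonicity, $I(a)=I(a_0)+o(\Theta)$. Put $A:=\{\lambda_B>a,\ \Xi\le3I(a)\}$. By \eqref{Chernoff}, $\PP(A)\sim\GG(a)$. On $A$ we have $\varrho\asymp I_0$ and $|S|\le\Xi/K=o(I_0)$.

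Let $T_\sigma$ multiply each $e_x:=E_x-K$, $x\in S$, by $1+\sigma/\varrho$. It preserves $S$ and adds $\sigma$ to $\varrho$. Given $S$, the field off $S$ and the ratios $e_x/\varrho$, the density of $\varrho$ is proportional to $\varrho^{|S|-1}e^{-\varrho}$. So for $|\sigma|\le c\Theta$ with $c$ small, and every event $A'\subset A$,
\begin{equation}\label{RN}
\PP(T_\sigma A')=e^{-\sigma+o(|\sigma|)}\,\PP(A').
\end{equation}
Let $\psi$ be the ground state in $B$ and put
\[
Y:=\frac1\varrho\sum_{x\in S}\psi(x)^2e_xU'(E_x).
\]
Using $\psi$ as a test function for the stretched field, we get on $A$
\begin{equation}\label{response}
\lambda_B(T_\sigma\xi)\ge\lambda_B(\xi)+\sigma Y-|\sigma|(Y+b)\bigl(C|\sigma|/\Theta+o(1)\bigr).
\end{equation}
Indeed, for $|\theta|\le|\sigma|/\varrho\le C\vartheta|\sigma|/\Theta$, we have
\[
U'(E_x+\theta e_x)/U'(E_x)=1+O(|\sigma|/\Theta)+o(1).
\]
In cases (A) and (B) this holds for all $x\in S$, by regular variation. In case (C) it holds when $e_x\le C_1\log R$. If $C_1$ is large, the remaining sites contribute $O(|\sigma|R^{-3}/\varrho)=o(|\sigma|b)$, both to the change of the eigenvalue bound and to $\sigma Y$.

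Fix $\epsilon\in(0,1)$. Let $A_+:=A\cap\{Y>(1+\epsilon)b\}$ and $A_-:=A\cap\{Y<(1-\epsilon)b\}$. Take $\tau>0$ small compared with $\epsilon$, and $\sigma:=\pm\tau\Theta$. By \eqref{response}, $T_\sigma A_\pm\subset\{\lambda_B>a+\sigma b(1\pm\epsilon/2)\}$. Then \eqref{RN} and Lemma~\ref{L:LD}(2) give
\[
e^{-\sigma+o(\Theta)}\PP(A_\pm)\le\GG(a)\exp\bigl\{-\sigma(1\pm\epsilon/2)+C\tau^2\Theta+o(\Theta)\bigr\}.
\]
Hence $\PP(A_\pm)\le\GG(a)e^{-\epsilon\tau\Theta/4}=o(\GG(a))$. In other words, $Y/b\to1$ in probability, conditionally on $\lambda_B>a$.

Now apply \eqref{RN} and \eqref{response} with $\sigma$ fixed. By monotonicity of $\GG$, we obtain
\[
\liminf\GG(a+sb)/\GG(a)\ge e^{-s}\qquad\text{for every }s\in\R .
\]
Using this for $(a_0,s)$ and for $(a_0+sb,-s)$ gives $\GG(a_0+sb)/\GG(a_0)\to e^{-s}$. The convergence is locally uniform, again by monotonicity. Finally, \eqref{transfer} and $1/r=o(b)$ give $\NN(a_0+sb)\sim r^{-d}\GG(a_0+sb)$, and so also $b\sim b(a_0)$.
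\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Theorem~\ref{T:tail} gives $L^d\NN(a_L+sb_L)\to e^{-s}$, so the convergence follows from Theorem~\ref{T1}(1).

For $a\in[a_{L^{2/3}},a_L]$, the value of $I_0$ at $a$ is of order $\log L$. Since $I_0$ is regularly varying with non-zero index, in $q$ or in $|a|$, we get $h(a)\asymp h(a_L)$ there. Each step $a\mapsto a+b(a)$ raises $\log(1/\NN)$ by $1+o(1)$. It thus takes order $\log L$ steps, each of order $b_L$, to pass from $a_{L^{2/3}}$ to $a_{L^{3/4}}$. Hence $g_L\asymp h(a_L)$.
\end{proof}

\subsection{Proof of Lemma~\ref{L:LD} in case (A)}
If $\gamma>0$, then $h\to\infty$ and $\max_B\xi-2d\le\lambda_B\le\max_B\xi$. Therefore $I(a_0+\tau h)\sim q(1+\gamma\tau)^{1/\gamma}$ for $|\tau|<1/\gamma$, and both claims follow.

Let $\gamma=0$. Then $U(e^\tau t)-U(t)=(\tau+o(1))\kappa(t)$ as $t\to\infty$. Let $|a-a_0|\le h/4$. If $E_x\ge C_1q$ on a cube of side $\lceil\nu\rceil$, with $C_1$ a large constant, then $\lambda_B>a$, because $\nu^{-2}\le h$. Hence $I(a)\le CI_0$.

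Next consider any field on a finite set with principal eigenvalue at least $a_0-h/2$ and ground state $\psi$. Put
\[
V:=\frac{\xi-a_0+h}h,\quad W:=\Bigl(\frac Eq\Bigr)^{1/(2d)}\1_{\{E\ge q/3\}},\quad\Xi':=\sum_xE_x\1_{\{E_x\ge q/3\}},\quad X:=\frac{\EE(\psi)}h .
\]
Potter's bounds give $V_+\le CW$. Also $\EE(\psi)\le C\nu^{-2}(1+X)$. So, by \eqref{GN},
\begin{equation}\label{apriori}
\tfrac12+X+\sum\psi^2V_-\le C\sum\psi^2W\le C(\Xi'/I_0)^{1/(2d)}(1+X)^{1/4}.
\end{equation}
This forces $\Xi'\ge cI_0$. On $\{\lambda_B>a\}$ we thus have $\varrho\ge\Xi'/2\ge cI_0$, and \eqref{Chernoff} gives $I(a)\ge cI_0$. This proves (1).

For (2), use \eqref{Chernoff} with $\theta=q^{-1/4}$ to pick one configuration with $\lambda_B>a$ and $\Xi\le(1+o(1))I(a)$. By \eqref{IMS}, there is a box $B'\subset B$ with $|B'|\le C\nu^dq^{1/4}$ and $\lambda_{B'}\ge a-o(h)$. Put $\hat E:=\max\{E,K\}$ on $B'$. Then
\[
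\sum_{B'}\hat E_x\le\Xi+K|B'|\le(1+o(1))I(a).
\]
Let $\psi,V,W$ now refer to the field $U(\hat E)$ on $B'$. By \eqref{apriori}, $\sum\psi^2V_-$ and $\sum\psi^2W$ are bounded. For a large fixed $J$, slow variation gives:
\begin{itemize}
\item $\kappa(\hat E)\sim h$ where $q/J\le\hat E\le Jq$;
\item $\kappa(\hat E)+h\le CJ^{-1/(4d)}hW$ where $\hat E>Jq$;
\item $\kappa(\hat E)+h\le ChV_-/\log J$ where $\hat E<q/J$.
\end{itemize}
The last bound holds because $U(q)-U(\hat E)$ dominates both $U(J\hat E)-U(\hat E)$ and $U(q)-U(q/J)$. Letting $J\to\infty$, we get $\sum\psi^2\kappa(\hat E)\sim h$.

Consequently, for fixed $\tau\in\R$, the event $\{E\ge e^\tau\hat E\text{ on }B'\}$ implies $\lambda_B>a+(\tau-o(1))h$. Computing its probability,
\[
I\bigl(a+(\tau-o(1))h\bigr)\le(e^\tau+o(1))I(a).
\]
Applying this from $a_0$ to $a_0+\tau h$ and back gives $I(a_0+\tau h)\sim e^\tau I(a_0)$. \qed

\subsection{Proof of Lemma~\ref{L:LD} in cases (B) and (C)}
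Let $a/a_0\in[\frac12,2]$. Note that $km^2\le R^{1/4}$. Requiring $\eta\le R^{-2}/4$ on a cube of side $CR$ shows that $I(a)\le CI_0$.

If $\lambda_B>a$, the ground state $\psi$ satisfies
\begin{equation}\label{energy}
\EE(\psi)+\sum\eta\psi^2<|a|\le2R^{-2}.
\end{equation}
Each cell of $B\setminus S$ contains a site with $\eta\ge\eta_1$. Comparing $\psi$ along paths to that site gives
\[
\sum_{B\setminus S}\psi^2\le CkR^{-2}(\eta_1^{-1}+m)=o(1).
\]
So $\{x\in S\colon\eta(x)\le8R^{-2}\}$ carries at least half of the mass of $\psi^2$. By \eqref{GN} it has at least $cR^d$ sites. Each of them contributes at least $\Phi(8R^{-2})-K\ge cq$ to $\varrho$. With \eqref{Chernoff}, this proves (1).

For (2), we prove the following dilation inequality. If $\mu\in[\frac12,2]$, $\mu=1+O(\vartheta)$ and $\mu^{-2}a/a_0\in[\frac23,\frac32]$, then
\begin{equation}\label{dilate}
I\bigl(\mu^{-2}a-o(\vartheta h)\bigr)\le\mu^{d+2\beta}I(a)+o(\Theta).
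\end{equation}
If $\mu^{-2}a_0=a_0+\tau\vartheta h$, then $\mu^{d+2\beta}=1+\tau\vartheta+O(\tau^2\vartheta^2)$. So (2) follows by applying \eqref{dilate} in both directions and using monotonicity. Since $1/m=o(\vartheta)$, we may assume that $m':=\mu m$ is an integer. Put $k':=(m')^d$.

\smallskip\emph{The cost of a cell.} Let $c_k(y)$ be minus the logarithm of the probability that the mean of $k$ copies of $\eta(0)$ is at most $y$. Uniformly in $y\le4\eta_1$, and also with $k'$ in place of $k$,
\[
c_k(y)=\begin{cases}k\,\Phi(y)(1+o(1))&\text{in case (B)},\\ k\,[\alpha\log(1/y)+\text{const}+o(1)]&\text{in case (C)}.\end{cases}
\]
In case (C) we have $ky\to0$, so the density of $\eta(0)$ is $(c'+o(1))z^{\alpha-1}$ on the relevant range. The formula then follows from the Dirichlet integral and Stirling's formula.

In case (B) the upper bound is immediate. For the lower bound, regular variation and convexity of $z^{-\beta}$ give $\Phi(z)\ge\Phi(y)(1+\beta-\beta z/y-o(1))$, uniformly in $z$. A mean at most $y$ therefore forces $\sum\Phi(\eta(x))\ge(1-o(1))k\Phi(y)$. The variables $\Phi(\eta(x))$ are dominated by standard exponentials, so Chernoff's bound applies.

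In both cases we conclude that $c_k(\eta_1)\asymp kK$ and
\begin{equation}\label{cellcost}
c_{k'}(\mu^{-2}y)\le(\mu^{d+2\beta}+o(\vartheta))\,c_k(y),\qquad y\le\eta_1 .
\end{equation}

\smallskip\emph{Coarse graining.} Call a cell $J\subset B$ \emph{clear} if the mean $\bar\eta_J$ of $\eta$ on $J$ is less than $\eta_1$. Let $\varphi:=\bar\eta_J$ on clear cells and $\varphi:=\eta_1$ on all other cells. Put $\mathcal C:=\sum_{J\text{ clear}}c_k(\bar\eta_J)$.

The contribution of a cell to $\mathcal C$ is stochastically dominated by $E\1_{\{E\ge ckK\}}$. The proof of \eqref{Chernoff} therefore applies to $\mathcal C$, with $\theta=m^{-1/2}=o(\vartheta)$. So we can fix one configuration with $\lambda_B>a$ and $\mathcal C\le I(a)+o(\Theta)$. Its clear cells contain at most $CI_0/K$ sites.

Let $v$ be the step function whose value $v_J$ on each cell is the mean of $\psi$ there. The Poincar\'e and Cauchy--Schwarz inequalities give
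\[
\|\psi-v\|^2\le Cm^2R^{-2},\qquad\mathcal D:=m^{d-2}\sum_{\{J,J'\}\colon J\sim J'}(v_J-v_{J'})^2\le\EE(\psi).
\]
On $B$, choose $0\le\tilde\eta\le\eta$ with cell means $\varphi$. Then $\tilde\eta\le k\eta_1$, so
\[
\|\varphi^{1/2}v\|=\|\tilde\eta^{1/2}v\|\le\|\eta^{1/2}\psi\|+(k\eta_1)^{1/2}\|\psi-v\|.
\]
Since $km^2\eta_1\le R^{-1}$, the bound \eqref{energy} yields
\begin{equation}\label{coarse}
\mathcal D+\sum\varphi v^2\le|a|(1+CR^{-1/2}).
\end{equation}
In particular, the cells that are not clear contribute at most $CR^{-1/2}$ to $\|v\|^2$.

Put $\zeta^2:=R^{-1/4}K/I_0$ and $\hat v:=(v-\zeta)_+$. Treating clear and other cells separately gives $\|v-\hat v\|^2\le CR^{-1/4}$. Let $\mathcal A$ consist of the cells where $v>\zeta$ and all cells touching them, including diagonally. A cell of $\mathcal A$ either has $v>\zeta/2$, or lies within a bounded number of cells of a jump of $v$ of size at least $\zeta/(2d)$. By \eqref{coarse}, the cells of $\mathcal A$ that are not clear thus contain at most
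\begin{equation}\label{dear}
C\zeta^{-2}(R^{-1/2}+m^2R^{-2})\le CR^{-1/4}I_0/K
\end{equation}
sites.

\smallskip\emph{Dilation.} Replace each cell $J$ by the corresponding cell $J^*$ of the tiling with side $m'$. For a fresh sample of the field, consider the event that the mean of $\eta$ on $J^*$ is at most $\mu^{-2}\varphi_J$ for every $J\in\mathcal A$. By \eqref{cellcost} and \eqref{dear}, its probability is at least
\begin{equation}\label{prob}
\exp\{-\mu^{d+2\beta}I(a)-o(\Theta)\}.
\end{equation}
Let $v^*$ equal $\hat v_J$ on $J^*$, and let $f(x)$ be the mean of $v^*$ over $x+\{0,\dots,m'-1\}^d$. Then $f$ is supported in $\bigcup_{J\in\mathcal A}J^*$, which lies in a cube of side $3r$. Jensen's inequality gives
\[
\EE(f)\le\mu^{d-2}\mathcal D,\qquad\|f-v^*\|^2\le Cm^2R^{-2},\qquad\|f\|^2\ge\mu^d(1-CR^{-1/8}).
\]
On our event, $\eta\le Ck\eta_1$ on these cells. Hence
\[
\|\eta^{1/2}f\|\le\mu^{d/2-1}\|\varphi^{1/2}v\|+CR^{-3/2}.
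\]
By \eqref{coarse}, the principal eigenvalue of the cube then exceeds $\mu^{-2}a(1+CR^{-1/8})=\mu^{-2}a-o(\vartheta h)$. Finally, \eqref{IDS} and \eqref{transfer} give $\PP(\lambda_{\Lambda_{3r}}>a'')\le C\GG(a''-C/r)$ at this level $a''$. Together with \eqref{prob}, this proves \eqref{dilate}. \qed

\end{document}
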